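\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\SE}{\mathsf{S}}
\newcommand{\Un}{\mathsf{U}}
\newcommand{\Fi}{\mathsf{F}}
\newcommand{\No}{\mathsf{N}}
\newcommand{\dbar}{\,\|\,}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\hat}{\widehat}

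\title{Efficient Bayes-optimal inference of rankings\\ planted in random tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each edge of a tournament on $n$ vertices agrees with a hidden ranking independently with probability $\frac12+\gamma$. We show that recovering the ranking has no statistical-computational gap, even in the leading constant. For every $\epsilon>0$ there is a polynomial-time algorithm whose expected Kendall tau error is at most $1+\epsilon$ times that of the best estimator, for all $n$ and all $\gamma$. For $\gamma\le\frac14$ its running time is linear in the number of edges. We also identify the optimal error. At the critical scale $\gamma\asymp n^{-1/2}$ it is described by an infinite-dimensional state evolution equation, which we prove has a unique solution. For $n^{-1/2}\ll\gamma\ll1$ it is asymptotic to a constant times $n/\gamma^2$, and the constant lies in $[\frac18,\frac14]$. The main tool is an exact Pythagorean identity for the Kullback-Leibler divergence, which forces belief propagation to be optimal. Finally, we find the limiting error of the best test for the presence of a ranking when $\gamma\asymp n^{-3/4}$.
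\end{abstract}

\tableofcontents

\section{Introduction}

We ask how much can be learned about a ranking of $n$ items from one noisy comparison of each pair. The ranking is a uniformly random permutation $\pi\in S_n$, and we write $\pi(i,j)=\sgn(\pi(j)-\pi(i))$. We observe a skew-symmetric matrix $T$ whose entries above the diagonal are independent given $\pi$, with
\[
T_{i,j}=\begin{cases}+\pi(i,j)&\text{with probability }\frac12+\gamma,\\ -\pi(i,j)&\text{with probability }\frac12-\gamma,\end{cases}
\]
where $\gamma\in[0,\frac12]$ is the \emph{signal}. We view $T$ as a tournament and call its law $\sP=\sP_{n,\gamma}$ the \emph{planted model}. The \emph{null model} $\sQ$ is the case $\gamma=0$. The error of an estimate $\hat\pi$ is the Kendall tau distance $d(\hat\pi,\pi)$, the number of pairs that $\hat\pi$ and $\pi$ order differently. Its expectation is the \emph{risk}, and
\[
\sR(n,\gamma)=\min_{A}\ \EE\, d(A(T),\pi)
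\]
is the smallest risk of any estimator $A$, efficient or not.

Kunisky, Spielman, and Yu \cite{KSY} showed that $\sP$ becomes distinguishable from $\sQ$ at the scale $\gamma\asymp n^{-3/4}$, and that $\pi$ becomes recoverable at the scale $\gamma\asymp n^{-1/2}$. These results locate the transitions but do not say how well each task can be done. We take up three questions:
\begin{enumerate}
\item What is the smallest error probability of a test between $\sP$ and $\sQ$?
\item What is $\sR(n,\gamma)$, including the leading constant?
\item How close to $\sR(n,\gamma)$ can a polynomial-time algorithm come?
\end{enumerate}

\subsection{Main Contributions}

\begin{enumerate}
\item For detection with $\gamma\sim cn^{-3/4}$, the smallest sum of Type~I and Type~II errors tends to $2\Phi(-\sqrt2c^2/3)$. The degree 2 statistic of \cite{KSY} attains it.
\item For recovery, if $4\gamma^2n\to\lambda<\infty$ then $\sR(n,\gamma)\sim\rho(\lambda)\binom n2$, where $\rho(\lambda)$ is determined by the unique solution of a fixed point equation. If $\gamma^2n\to\infty$ then $\sR(n,\gamma)=(\kappa(\gamma)+o(1))\,n/\gamma^2$ for a continuous function $\kappa$ with $\frac18\le\kappa(0)\le\frac14$.
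\item Our main result is that a polynomial-time algorithm has risk at most $(1+\epsilon)\sR(n,\gamma)$, with no restriction on $n$ or $\gamma$.
\end{enumerate}

\subsection{Related Works}

The closest work is \cite{KSY}, whose results reappear in the study of ranked communities \cite{KSWY}. Its recovery algorithm, Ranking By Wins, sorts the items by out-degree. At $\gamma=cn^{-1/2}$, the integral formula in \cite[Section 5.2]{KSY} shows that this misorders a fraction of pairs of order $1/c$ for large $c$. The optimal fraction is of order $1/c^2$.\footnote{That section also states a bound decaying like $e^{-\gamma^2n}$, which is incompatible with Theorem~\ref{thm:value}. It rests on \cite[Lemma 4.4]{KSY}, where the function claimed to be concave is convex. The thresholds of \cite{KSY} are unaffected, and we do not use that bound.}

Our model is also called \emph{noisy sorting}. For constant $\gamma$, Braverman and Mossel \cite{BM} compute the maximum likelihood ranking in polynomial time and show that its error is $O(n)$. For constant $\gamma>\frac14$, this order of error is attainable in time $O(n\log n)$ \cite{GLLP}. Mao, Weed, and Rigollet \cite{MWR} proved that the minimax risk has order $\min\{n/\gamma^2,n^2\}$ for $\gamma$ bounded away from $\frac12$, in a class of models containing ours. Their optimal estimator is inefficient. They also gave an efficient multistage algorithm that loses logarithmic factors, for constant $\gamma$ and pairs sampled with replacement. The best efficient guarantee we know of for general $\gamma$ is due to Graf, Carpentier, and Verzelen \cite{GCV}. They treat a much broader class of models under Poisson sampling, and come within a factor $O(\log^{5/2}n)$ of the minimax rate. For our model we replace these losses by $1+\epsilon$. Our bisection step uses the idea, present in both \cite{MWR} and \cite{GCV}, of repeating a score-based sort on a smaller set of items.

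Belief propagation for rankings, with each item given a position in $[0,1]$, was proposed by Cantwell and Moore \cite{CM}. They conjectured that the cavity method is exact on sparse random comparison graphs. We analyze a dense version of their update, and do not address the sparse conjecture.

For spiked matrix models of finite rank, message passing is analyzed through state evolution \cite{BaM}, and it is known to be optimal when the relevant fixed point is unique \cite{DAM,LM}. Uniqueness fails for some priors. In our model the signal matrix has unbounded rank, and the state is a kernel on $[0,1]^2$. We borrow the device of adding one vertex from the cavity method \cite{ASS}, and the comparison of fixed points by channel degradation from work such as \cite{YP}. The identities in Lemmas~\ref{lem:pyth-limit} and~\ref{lem:pyth}, and their use to prove uniqueness and optimality, are new to our knowledge.

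\section{Main Results}

\subsection{Notations}

We write $D(\cdot\dbar\cdot)$ for the Kullback-Leibler (KL) divergence, $I(\cdot\,;\cdot)$ for mutual information, and $\Phi$ for the standard normal distribution function. The letter $C$ denotes an absolute constant that may change between appearances. For permutations, $\|\sigma-\pi\|_\infty=\max_i|\sigma(i)-\pi(i)|$.

Algorithms are randomized and receive $\gamma$ as an input. Real arithmetic, elementary functions, and biased coin flips have unit cost. Relabeling the items at random makes the risk of an estimator the same for every $\pi$, and we always do so. In particular, $\sR(n,\gamma)$ is also the minimax risk.

\subsection{Detection}

The statistic of \cite{KSY}, normalized, is
\[
Z=\frac{f(T)}{\sqrt{n^3/2}},\qquad f(T)=\sum_{i}\ \sum_{j<k:\ j,k\ne i}T_{i,j}T_{i,k}.
\]

\begin{theorem}[Optimal detection]\label{thm:detection}
Suppose $\gamma n^{3/4}\to c\in(0,\infty)$, and let $\theta=2\sqrt2c^2/3$. Then $\log\frac{d\sP}{d\sQ}-(\theta Z-\theta^2/2)\to0$ in probability under $\sQ$. The smallest sum of Type~I and Type~II errors of any test tends to $2\Phi(-\theta/2)$, and thresholding $Z$ at $\theta/2$ attains this limit.
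\end{theorem}

\subsection{Recovery}

\begin{theorem}[Optimal recovery in polynomial time]\label{thm:main}
For every $\epsilon>0$ there is an algorithm that, for all $n$ and all $\gamma\in[0,\frac12]$, outputs a ranking $\hat\pi$ with
\[
\EE\,d(\hat\pi,\pi)\le(1+\epsilon)\,\sR(n,\gamma).
\]
It runs in time $O_\epsilon(n^2)$ if $\gamma\le\frac14$, and in time $O_\epsilon(n^C)$ otherwise.
\end{theorem}

To describe $\sR(n,\gamma)$ we need a limiting model for a single item. Let $\sM$ be the compact space of probability measures on $[0,1]$ with the weak topology. For $\mu,\mu'\in\sM$, put
\[
g_\mu(x)=\int\sgn(y-x)\,\mu(dy),\qquad w(\mu,\mu')=\iint\sgn(y-x)\,\mu(dx)\,\mu'(dy).
\]

\begin{definition}[Gaussian channel]\label{def:channel}
A \emph{kernel} is a symmetric, positive semidefinite, Lipschitz function $K$ on $[0,1]^2$. Let $G$ be a centered Gaussian process with covariance $K$ and continuous paths, and let $X$ be independent and uniform on $[0,1]$. The \emph{channel} $K$ outputs $H=K(\cdot,X)+G$. The posterior law of $X$ given $H$ is
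\[
\mu(dx)\propto\exp\big(H(x)-\tfrac12K(x,x)\big)\,dx .
\]
We write $\nu_K$ for the law of $(X,\mu)$, and set $\SE(K)(x,y)=\EE[g_\mu(x)g_\mu(y)]$.
\end{definition}

\begin{theorem}[Unique fixed point]\label{thm:unique}
For every $\lambda\ge0$, exactly one kernel $K_\lambda$ satisfies $K_\lambda=\lambda\SE(K_\lambda)$. It is the uniform limit of the iterates of $K\mapsto\lambda\SE(K)$ started from $0$.
\end{theorem}

Let $\mu,\mu'$ be the posteriors in two independent copies of the channel $K_\lambda$, and define
\begin{equation}\label{eq:rho}
\rho(\lambda)=\frac12-\frac12\sup_{u}\ \EE\big[\sgn(u(\mu')-u(\mu))\,w(\mu,\mu')\big],
\end{equation}
where $u:\sM\to\RR$ ranges over measurable functions. This is the smallest probability of misordering two items when each is given a score that depends on its own posterior.

\begin{theorem}[The optimal risk]\label{thm:value}
The following hold:
\begin{enumerate}
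\item If $n\to\infty$ and $4\gamma^2n\to\lambda\in[0,\infty)$, then $\sR(n,\gamma)/\binom n2\to\rho(\lambda)>0$.
\item If $\gamma^2n\to\infty$, then $\sR(n,\gamma)=(\kappa(\gamma)+o(1))\,n/\gamma^2$, where
\[
\kappa(\gamma)=\gamma^2\sup_{m}\frac{\sR(m,\gamma)}m\quad(\gamma>0),\qquad \kappa(0)=\sup_\lambda\frac{\lambda\rho(\lambda)}8=\lim_{\lambda\to\infty}\frac{\lambda\rho(\lambda)}8 .
\]
The function $\kappa$ is continuous on $[0,\frac12]$ and positive on $[0,\frac12)$.
\item We have $\frac18\le\kappa(0)\le\frac14$.
\end{enumerate}
\end{theorem}

The proofs at the critical scale run as follows. Add one item to the tournament, and compare three situations: it is ranked first, it has a uniformly random rank, or its edges are pure noise. Two KL divergences between these situations have a known sum. Any algorithm gives lower bounds on both, and for belief propagation the lower bounds already add up to the whole sum. So belief propagation leaves no information unused. Above the critical scale, we spend a small part of the signal to cut the items into blocks, each of which is an instance at the critical scale.

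\begin{remark}
The constants in $O_\epsilon(\cdot)$ come from compactness arguments, and we do not bound them. We have no closed form for $\rho$ or $\kappa$. We also leave open whether Theorem~\ref{thm:main} holds when $\gamma$ is unknown.
\end{remark}

\subsection{Posterior Marginals and Mutual Information}

For a kernel $K$, let $\Un_K$ be the law of $H$, let $\Fi_K$ be its law given $X=0$, and let $\No_K$ be the law of $G$. The letters stand for uniform, first, and noise. Put
\[
\chi(K)=D(\Fi_K\dbar\Un_K),\qquad\psi(K)=D(\Un_K\dbar\No_K).
\]

\begin{theorem}[Posterior at the critical scale]\label{thm:posterior}
Suppose $4\gamma^2n\to\lambda\in(0,\infty)$. The following hold:
\begin{enumerate}
\item For every $\eta>0$, an $O(n^2)$-time algorithm outputs $\hat\mu_1,\dots,\hat\mu_n\in\sM$ with
\[
\limsup_{n\to\infty}\frac1{n^2}\sum_{i,j}\EE\Big(\EE[\pi(i,j)\mid T]-w(\hat\mu_i,\hat\mu_j)\Big)^2\le\eta .
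\]
\item We have $\frac1nI(\pi;T)\to\frac1\lambda\int_0^\lambda\chi(K_u)\,du$.
\end{enumerate}
\end{theorem}

\section{Proof of the Detection Limit}

We use a standard second moment argument, of the kind found in \cite{Janson}.

\begin{proof}[Proof of Theorem~\ref{thm:detection}]
Condition on $\pi$ and write $T_{i,j}=2\gamma\pi(i,j)+\xi_{i,j}$. Then $f(T)$ is the sum of three terms: the constant $4\gamma^2\binom n3$, a linear form in $\xi$ of variance $O(\gamma^2n^4)=o(n^3)$, and $f(\xi)$. The last is a quadratic form in independent, centered, bounded variables of equal variance, and its own variance is $(1+o(1))n^3/2$. Its matrix has zero diagonal, operator norm $O(n)$, and Frobenius norm of order $n^{3/2}$. Such a form is asymptotically normal whenever the ratio of these two norms tends to zero \cite{deJong}. Hence, with $N$ standard normal, $Z$ converges in law to $N+\theta$ under $\sP$, and likewise to $N$ under $\sQ$.

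Let $L=d\sP/d\sQ$, and let $\pi'$ be an independent copy of $\pi$. By the inversion table of a uniform permutation, $\sum_{i<j}\pi(i,j)\pi'(i,j)$ is a sum of independent centered variables $U_1,\dots,U_n$ with $|U_k|<n$ and $\EE U_k^2=(k^2-1)/3$. Since $\gamma^2n\to0$,
\[
\EE_\sQ L^2=\EE\prod_{i<j}\big(1+4\gamma^2\pi(i,j)\pi'(i,j)\big)\le\prod_{k}\EE e^{4\gamma^2U_k}=\exp\Big((1+o(1))\frac{16\gamma^4n^3}{18}\Big)\to e^{\theta^2}.
\]
Put $\ell(z)=e^{\theta z-\theta^2/2}$. For bounded continuous $\varphi$, expanding the square gives
\[
\limsup\EE_\sQ(L-\varphi(Z))^2\le e^{\theta^2}-2\EE\varphi(N+\theta)+\EE\varphi(N)^2=\EE(\ell(N)-\varphi(N))^2 .
\]
Taking $\varphi=\min\{\ell,t\}$ and $t\to\infty$ shows that $L-\ell(Z)\to0$ in probability, which gives the first claim. The smallest total error is $\EE_\sQ\min\{L,1\}\to\EE\min\{\ell(N),1\}=2\Phi(-\theta/2)$. The two limit laws of $Z$ show that the threshold test attains it.
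\end{proof}

\section{Tools for Analysis of the Gaussian Channel}

In this section we prove Theorem~\ref{thm:unique}. Write $h(x)=H(x)-\frac12K(x,x)$. By the Cameron-Martin formula, the law of $H$ given $X=z$ has density $e^{h(z)}$ with respect to $\No_K$. This justifies the formula for $\mu$, and shows that $\Un_K$ has density $\int_0^1e^{h(x)}dx$. Since $\mu$ is the posterior of $X$,
\begin{equation}\label{eq:calib}
\SE(K)(x,y)=\EE[g_\mu(x)\sgn(X-y)] .
\end{equation}
Thus $\SE(K)$ is a kernel, bounded by $1$ and $2$-Lipschitz in each variable. We often use that $\mu\mapsto g_\mu(x)$ and $w$ are continuous at atomless measures, and that $\mu$ is atomless under $\nu_K$. We write $K\preceq K'$ if $K'-K$ is positive semidefinite.

\begin{lemma}\label{lem:monotone}
The following hold for kernels:
\begin{enumerate}
\item If $K^{(t)}\to K$ uniformly, with a common Lipschitz constant, then $\nu_{K^{(t)}}\to\nu_K$ weakly and $\SE(K^{(t)})\to\SE(K)$ pointwise.
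\item If $K\preceq K'$, then $\SE(K)\preceq\SE(K')$, $\chi(K)\le\chi(K')$, and $\psi(K)\le\psi(K')$. The last inequality is strict unless $K=K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For Part 1, the Gaussian processes are tight in $C[0,1]$ by Kolmogorov's criterion, and their finite-dimensional laws converge. The posterior is a continuous function of $h\in C[0,1]$, so both claims follow.

For Part 2, put $\Delta=K'-K$, and pass the same $X$ through the channels $K$ and $\Delta$ with independent noise, obtaining $H$ and $H''$. Then $H'=H+H''$ is an output of the channel $K'$. The densities above show that $H'$ is a sufficient statistic for the pair $(H,H'')$, also when the pure noise law is included. So if $\mu'$ is the posterior given $H'$, then $g_\mu=\EE[g_{\mu'}\mid H]$, and $\SE(K')-\SE(K)$ is the covariance of $g_{\mu'}-g_\mu$. The inequality for $\chi$ is data processing.

The KL divergence from a product measure is at least the sum of the divergences of the marginals, so $\psi(K')\ge\psi(K)+\psi(\Delta)$. If $\psi(\Delta)=0$, then $\Un_\Delta=\No_\Delta$. Comparing second moments gives $\int\Delta(x,z)^2dz=0$ for every $x$, so $\Delta=0$.
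\end{proof}

\begin{lemma}[Pythagorean identity in the limit]\label{lem:pyth-limit}
If $K=\lambda\SE(K)$, then $\chi(K)+\psi(K)=\lambda/2$.
\end{lemma}

\begin{proof}
Define
\[
\phi(z)=\EE\log\int_0^1\exp\big(G(x)+K(x,z)-\tfrac12K(x,x)\big)\,dx .
\]
Since $g_\mu(0)=1$, we have $K(0,0)=\lambda$. From the densities, $\psi(K)=\int_0^1\phi(z)\,dz$ and $\chi(K)=\lambda/2-\phi(0)$. It therefore suffices to show that $\phi$ is constant.

Let $\bar\mu_z=\EE[\mu\mid X=z]$. Because $K$ is Lipschitz, $\bar\mu_z$ is continuous in $z$ in total variation. By \eqref{eq:calib} and the fixed point equation,
\[
K(x,z)=\lambda\int_0^1g_{\bar\mu_t}(x)\sgn(t-z)\,dt,\qquad\text{so}\qquad\partial_zK(x,z)=-2\lambda\,g_{\bar\mu_z}(x).
\]
This derivative is bounded and continuous, so we may differentiate under the expectation:
\[
\phi'(z)=\int\partial_zK(x,z)\,\bar\mu_z(dx)=-2\lambda\,w(\bar\mu_z,\bar\mu_z)=0,
\]
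because $w$ is antisymmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By Lemma~\ref{lem:monotone}, the iterates from $0$ increase in the order $\preceq$. They are bounded, so their quadratic forms converge, and hence they converge pointwise. They share a Lipschitz constant, so the convergence is uniform and the limit $K_\lambda$ is a fixed point. Any fixed point $K$ dominates every iterate, so $K\succeq K_\lambda$. If $K\ne K_\lambda$, then $\chi(K)+\psi(K)>\chi(K_\lambda)+\psi(K_\lambda)$, which contradicts Lemma~\ref{lem:pyth-limit}.
\end{proof}

\section{Proofs of Recovery at the Critical Scale}

In this section we prove Theorem~\ref{thm:posterior} and Part 1 of Theorem~\ref{thm:value}. We generate $\pi$ as the ranks of independent uniform \emph{positions} $X_1,\dots,X_n\in[0,1]$, so that $\pi(i,j)=\sgn(X_j-X_i)$. For estimates $\hat\mu_1,\dots,\hat\mu_n\in\sM$ computed from $T$, put
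\[
\hat\nu=\frac1n\sum_i\delta_{(X_i,\hat\mu_i)} .
\]
Let $\dist$ be the $1$-Wasserstein distance for a metric of diameter $1$ on $[0,1]\times\sM$. It is convex and metrizes weak convergence.

\subsection{Belief Propagation Algorithm}

We first show that the edges of a fresh item behave like a Gaussian channel.

\begin{lemma}\label{lem:row}
Let $K$ be a kernel and $K^+=\lambda\SE(K)$. Suppose that $m\to\infty$, that $4\gamma^2m\to\lambda$, and that the empirical measure of deterministic pairs $(x_j,\mu_j)_{j\le m}$ converges to $\nu_K$. For independent signs $t_j$, put
\[
\hat H(x)=\sqrt{\lambda/m}\,\sum_jt_j\,g_{\mu_j}(x).
\]
If $\EE t_j=2\gamma\sgn(x_j-z)$ for a fixed $z\in[0,1]$, then the finite-dimensional laws of $\hat H$ converge to those of the output of the channel $K^+$ given $X=z$. If $\EE t_j=0$, they converge to those of $\No_{K^+}$.
\end{lemma}

\begin{proof}
By weak convergence and \eqref{eq:calib},
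\[
\frac\lambda m\sum_jg_{\mu_j}(x)g_{\mu_j}(y)\to K^+(x,y),\qquad\frac\lambda m\sum_jg_{\mu_j}(x)\sgn(x_j-z)\to K^+(x,z).
\]
These give the limiting covariance and mean. The summands of $\hat H$ are independent and $O(m^{-1/2})$, so the central limit theorem applies.
\end{proof}

Call a law $\nu$ \emph{attainable at $\lambda$} if the following holds. For every accuracy $\eta>0$, there are a tolerance $\zeta>0$ and an $O(n^2)$-time algorithm, with outputs $\hat\mu_i$ supported on a fixed finite set, such that
\[
\EE\dist(\hat\nu,\nu)\le\eta\quad\text{whenever }n\ge1/\zeta\text{ and }|4\gamma^2n-\lambda|\le\zeta .
\]

\begin{proposition}\label{prop:bp}
For every $\lambda\ge0$, the law $\nu_{K_\lambda}$ is attainable at $\lambda$.
\end{proposition}

\begin{proof}
Weak limits of attainable laws are attainable. The law for $K=0$ is attained by outputting the uniform measure on a fine grid. By Theorem~\ref{thm:unique} and Lemma~\ref{lem:monotone}, it suffices to show that if $\nu_K$ is attainable, then so is $\nu_{K^+}$ for $K^+=\lambda\SE(K)$.

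Fix an equally spaced grid $\Gamma\subset[0,1]$, and divide the items into $k$ groups of nearly equal size. For each group, let $J$ be the set of items outside it, and do the following.
\begin{enumerate}
\item Run an algorithm for $\nu_K$ on the tournament restricted to $J$, obtaining $(\mu_j)_{j\in J}$.
\item For each $i$ in the group, output the probability measure on $\Gamma$ with
\[
\hat\mu_i(\{x\})\propto\exp\Big(\sqrt{\frac\lambda{|J|}}\sum_{j\in J}T_{i,j}\,g_{\mu_j}(x)-\frac\lambda{2|J|}\sum_{j\in J}g_{\mu_j}(x)^2\Big).
\]
\end{enumerate}
For fixed parameters this takes time $O(n^2)$. We now choose the parameters, given $\eta$.

Let $\nu^\Gamma$ be defined like $\nu_{K^+}$, but with the posterior replaced by the measure on $\Gamma$ with weights proportional to $e^{h(x)}$. Since $h$ is continuous, we can choose $\Gamma$ with $\dist(\nu^\Gamma,\nu_{K^+})\le\eta/4$.

Step 1 reads no edge that touches the group. So, given $(X_j,\mu_j)_{j\in J}$, the pairs $(X_i,\hat\mu_i)$ in the group are i.i.d., with some law $\nu'$. There is $\xi>0$ such that $\dist(\nu',\nu^\Gamma)\le\eta/4$ whenever $|J|\ge1/\xi$, $|4\gamma^2|J|-\lambda|\le\xi$, and the empirical measure of $(X_j,\mu_j)_{j\in J}$ is within $\xi$ of $\nu_K$. Indeed, a sequence of counterexamples would contradict Lemma~\ref{lem:row}. Use accuracy $\xi\eta/4$ in Step 1, so that the last condition fails with probability at most $\eta/4$.

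Finally, take $k$ large and then $\zeta$ small. This ensures that $|J|$ and $4\gamma^2|J|$ meet the requirements of both $\xi$ and the tolerance of Step 1. It also ensures that the empirical measure of each group is within $\eta/4$ of $\nu'$ in expectation, since the law of large numbers on a compact space is uniform in the underlying law. Summing the four errors and averaging over groups gives $\EE\dist(\hat\nu,\nu_{K^+})\le\eta$.
\end{proof}

\subsection{Information-Theoretic Optimality}

Add an item labeled $0$ to $T\sim\sP_{n,\gamma}$, obtaining a tournament $T^+$. We consider three laws of $T^+$. Under $\Un_n$, the new position $X_0$ is uniform, so that $\Un_n=\sP_{n+1,\gamma}$. Under $\Fi_n$, we set $X_0=0$. Under $\No_n$, the new edges are independent fair signs. Let $D_\gamma=2\gamma^2+O(\gamma^4)$ be the KL divergence of a sign with mean $2\gamma$ from a fair sign.

\begin{lemma}[Pythagorean identity]\label{lem:pyth}
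For all $n$ and all $\gamma<\frac12$,
\[
D(\Fi_n\dbar\Un_n)+D(\Un_n\dbar\No_n)=nD_\gamma .
\]
\end{lemma}

\begin{proof}
Let $p_m$ be the mass function of $\sP_{m,\gamma}$. Then
\[
\log\frac{d\Un_n}{d\No_n}=\log p_{n+1}(T^+)-\log p_n(T)+n\log2 .
\]
The function $p_m$ is invariant under relabeling the items, so its conditional law given the hidden ranking does not depend on that ranking. Hence each term on the right has the same expectation under $\Fi_n$ as under $\Un_n$. It follows that
\[
D(\Fi_n\dbar\No_n)=D(\Fi_n\dbar\Un_n)+\EE_{\Fi_n}\log\frac{d\Un_n}{d\No_n}=D(\Fi_n\dbar\Un_n)+D(\Un_n\dbar\No_n).
\]
Under $\Fi_n$ the new edges are i.i.d.\ with mean $2\gamma$ and independent of $T$. So the left side equals $nD_\gamma$.
\end{proof}

Suppose $4\gamma^2n\to\lambda\in(0,\infty)$. Call a sequence of estimates \emph{convergent} if $\hat\nu\to\nu_{K_\lambda}$ in probability. Such sequences exist, by Proposition~\ref{prop:bp} with slowly vanishing accuracy.

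\begin{proposition}\label{prop:optimal}
We have $D(\Fi_n\dbar\Un_n)\to\chi(K_\lambda)$. Moreover, every convergent sequence of estimates satisfies
\begin{equation}\label{eq:marginals}
\frac1{n^2}\sum_{i,j}\EE\Big(\EE[\pi(i,j)\mid T]-w(\hat\mu_i,\hat\mu_j)\Big)^2\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Write $K=K_\lambda$ and $S=\SE(K)$. Let $X'=(X_j')_{j\le n}$ be a sample from the posterior of the positions given $T$, drawn independently of everything else. Then $(X',\hat\mu)$ has the same law as $(X,\hat\mu)$. Fix $y\in[0,1]$ and put
\[
a_j=\sgn(X_j'-y)-g_{\hat\mu_j}(y).
\]
By \eqref{eq:calib}, for every $x$ we have in probability
\begin{equation}\label{eq:orth}
\frac1n\sum_ja_jg_{\hat\mu_j}(x)\to0,\qquad\frac1n\sum_ja_j^2\to v:=1-S(y,y).
\end{equation}
We will show that these residuals carry no information about the new item.

\emph{Step 1: limit laws.} Consider the statistics
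\[
\hat H(x)=\sqrt{\lambda/n}\sum_jT_{0,j}\,g_{\hat\mu_j}(x),\qquad A=\frac1{\sqrt n}\sum_jT_{0,j}\,a_j .
\]
They are obtained from $T^+$ by the same randomized map under all three laws. Apply Lemma~\ref{lem:row} conditionally on the positions and the estimates. Since $K=\lambda\SE(K)$, the finite-dimensional laws of $\hat H$ under $\Fi_n,\Un_n,\No_n$ converge to those of $\Fi_K,\Un_K,\No_K$ respectively.

Under $\No_n$, the central limit theorem and \eqref{eq:orth} show that $A$ converges jointly with $\hat H$ to an \emph{independent} centered Gaussian $N$ of variance $v$. Under $\Un_n$, given all positions, the estimates, and $X'$, the variable $A$ is asymptotically Gaussian with variance $v$ and mean $2\gamma\sqrt n\,Y_n$, where
\[
Y_n=\frac1n\sum_ja_j\sgn(X_j-X_0).
\]
As $|Y_n|\le2$, every subsequence has a further subsequence along which $Y_n$ converges in law to some $Y$. Along it, $A$ converges in law to $\sqrt\lambda Y+N$, with $N$ independent of $Y$.

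\emph{Step 2: comparing divergences.} Work along such a subsequence, and restrict $\hat H$ to a finite dyadic grid. The joint laws of $(\hat H,A)$ under $\Un_n$ are tight. We apply data processing, lower semicontinuity of KL divergence under weak convergence, and superadditivity of KL divergence from a product measure. Refining the grid then gives
\begin{align*}
\liminf D(\Fi_n\dbar\Un_n)&\ge\chi(K),\\
\liminf D(\Un_n\dbar\No_n)&\ge\psi(K)+D\big(\mathrm{Law}(\sqrt\lambda Y+N)\dbar\mathrm{Law}(N)\big).
\end{align*}
By Lemma~\ref{lem:pyth}, the sum of the two divergences on the left tends to $\lambda/2$. By Lemma~\ref{lem:pyth-limit}, $\chi(K)+\psi(K)=\lambda/2$ as well. Therefore $D(\Fi_n\dbar\Un_n)\to\chi(K)$, and $\sqrt\lambda Y+N$ has the law of $N$. Comparing second moments gives $Y=0$. The subsequence was arbitrary, so the first claim holds and $Y_n\to0$ in probability.

\emph{Step 3: the overlap.} Define
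\[
O_n(x,y)=\frac1n\sum_j\sgn(X_j-x)\sgn(X_j'-y).
\]
By \eqref{eq:calib}, $Y_n-(O_n(X_0,y)-S(X_0,y))\to0$ in probability. Since $X_0$ is uniform and independent and $y$ was arbitrary, $\EE\iint|O_n-S|\,dx\,dy\to0$.

Given its marginals, a law on $[0,1]^2$ is determined by the expectations of $\sgn(\cdot-x)\sgn(\cdot-y)$ for almost all $(x,y)$. It follows that the empirical measure of the pairs $(X_j,X_j')$ converges in probability to the law of two independent draws from $\mu$, where $\mu$ is the posterior in the channel $K$. Let $\pi'$ be the ranking given by $X'$, and let $\mu,\mu'$ be as in \eqref{eq:rho}. Then, in probability,
\[
\frac1{n^2}\sum_{i,j}\pi(i,j)\pi'(i,j)\to\EE\,w(\mu,\mu')^2 .
\]
Write $w_{ij}=w(\hat\mu_i,\hat\mu_j)$. Because $\hat\nu\to\nu_K$, the averages of $\pi(i,j)w_{ij}$, of $\pi'(i,j)w_{ij}$, and of $w_{ij}^2$ have this same limit. The left side of \eqref{eq:marginals} equals
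\[
\EE\,\frac1{n^2}\sum_{i,j}(\pi(i,j)-w_{ij})(\pi'(i,j)-w_{ij}),
\]
so it tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:posterior}]
For Part 1, use the algorithm of Proposition~\ref{prop:bp} with small enough accuracy. If no accuracy sufficed, a diagonal subsequence would be convergent and would violate \eqref{eq:marginals}.

For Part 2, let $I_m$ be the mutual information for $m$ items with the given $\gamma$. Then $I_m=\binom m2D_\gamma-D(\sP_{m,\gamma}\dbar\sP_{m,0})$. By the chain rule and Lemma~\ref{lem:pyth},
\[
I_{m+1}-I_m=mD_\gamma-D(\Un_m\dbar\No_m)=D(\Fi_m\dbar\Un_m).
\]
This is bounded for $m\le n$. By Proposition~\ref{prop:optimal}, it tends to $\chi(K_{t\lambda})$ when $m/n\to t>0$. Sum over $m$ and apply dominated convergence.
\end{proof}

\subsection{From Marginals to Rankings}

Ordering each pair by its more likely orientation need not give a ranking, so one more step is needed. We use that $d(\tau,\pi)=\frac12\binom n2-\frac12\sum_{i<j}\tau(i,j)\pi(i,j)$.

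\begin{proof}[Proof of Part 1 of Theorem~\ref{thm:value}]
The posterior in Definition~\ref{def:channel} has full support, so $|w(\mu,\mu')|<1$ almost surely and $\rho(\lambda)>0$. If $\lambda=0$, then $\rho=\frac12$. In that case a random ranking attains the limit, and no estimator does better, by the impossibility of weak recovery for $\gamma=o(n^{-1/2})$ \cite{KSY}. So let $\lambda>0$, let $\Lambda$ be the supremum in \eqref{eq:rho}, and fix $\eta>0$.

Partition $\sM$ into finitely many cells by thresholding finitely many moments, choosing thresholds so that $\mu$ lies on a cell boundary with probability zero. Let $w_0$ be the conditional expectation of $w(\mu,\mu')$ given the two cells, taken to be zero if either cell is null. It is antisymmetric. Moments generate the Borel sets of $\sM$, so by martingale convergence we may arrange that $\EE|w-w_0|\le\eta$. Let $\Lambda_0\le\Lambda$ be the maximum of the expectation in \eqref{eq:rho} over scores $u$ that list the cells in some order. For these scores, replacing $w$ by $w_0$ does not change the expectation.

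We claim that if the cell frequencies of $\mu_1,\dots,\mu_n$ converge to the cell probabilities, then
\begin{equation}\label{eq:cells}
\binom n2^{-1}\max_{\tau\in S_n}\sum_{i<j}\tau(i,j)\,w_0(\mu_i,\mu_j)\to\Lambda_0 .
\end{equation}
It is enough to find a maximizer in which every cell is an interval. Treat the cells one at a time. Items of one cell contribute nothing against each other, and interact identically with all other items. So we may move all of them to the gap among the other items that is best for a single one. The contribution changes linearly as the gap moves through an interval occupied by one cell, so the best gap can be chosen not to split any cell treated earlier. This proves \eqref{eq:cells}.

Applying \eqref{eq:cells} to i.i.d.\ copies of $\mu$, sorted by an arbitrary score $u$ with random tie-breaking, gives $\Lambda\le\Lambda_0+\eta$. Next apply it to a convergent sequence of estimates. Together with \eqref{eq:marginals}, this shows that every estimator $\hat\pi$ satisfies
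\[
\binom n2^{-1}\EE\sum_{i<j}\hat\pi(i,j)\pi(i,j)\le\Lambda_0+\eta+o(1)\le\Lambda+\eta+o(1).
\]

Conversely, run the algorithm of Proposition~\ref{prop:bp}, and sort the items by the best order $u$ of the cells, breaking ties at random. Up to $o(1)$, the left side above is then the expected integral of $\sgn(u(\mu')-u(\mu))\sgn(x'-x)$ against $\hat\nu\otimes\hat\nu$. This integral is continuous at $\nu_{K_\lambda}$, where it equals $\Lambda_0$. So for small enough accuracy the algorithm achieves at least $\Lambda-2\eta$, for all $(n,\gamma)$ within some tolerance of $\lambda$. As $\eta$ was arbitrary, the claim follows.
\end{proof}

\begin{proposition}\label{prop:leaf}
For all $B,\epsilon>0$, an $O_{B,\epsilon}(n^2)$-time algorithm has risk at most $(1+\epsilon)\sR(n,\gamma)$ whenever $4\gamma^2n\le B$.
\end{proposition}

\begin{proof}
Since $\rho(\lambda)>0$, the preceding proof gives for each $\lambda\in[0,B]$ an algorithm that works when $n$ is large and $4\gamma^2n$ is near $\lambda$. Finitely many of these neighborhoods cover $[0,B]$. For the finitely many remaining values of $n$, compute the optimal estimator by exhaustive search.
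\end{proof}

\section{Proofs of Recovery Above the Critical Scale}

In this section we prove Theorem~\ref{thm:main} and the rest of Theorem~\ref{thm:value}.

\subsection{Preliminaries}

\begin{lemma}[Superadditivity]\label{lem:super}
We have $\sR(n_1+n_2,\gamma)\ge\sR(n_1,\gamma)+\sR(n_2,\gamma)$.
\end{lemma}

\begin{proof}
Reveal which $n_1$ items come first. The tournaments on this set and on its complement are independent planted models, and the other edges are independent of both. Count only the errors within the two sets.
\end{proof}

The next lemma is a version of graph cloning \cite{BBH}.

\begin{lemma}[Splitting]\label{lem:split}
Let $\gamma',\gamma''\ge0$ with $\gamma'+\gamma''\le\gamma$. From $T$ we can generate in time $O(n^2)$ two tournaments that, given $\pi$, are independent and planted on $\pi$ with signals $\gamma'$ and $\gamma''$.
\end{lemma}

\begin{proof}
Write $\delta,\delta',\delta''$ for twice the signals, and assume $\delta>0$ and $\delta'\le\delta''$. Replace each edge $t$ by a pair of signs $(t',t'')$ with probability
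\[
\tfrac14\big(1+\delta'\delta''t't''+t(\delta't'+\delta''t'')/\delta\big).
\]
This is nonnegative, because $\delta'+\delta''\le\delta$ and $\delta'\delta''+(\delta''-\delta')/\delta\le\delta''/\delta\le1$. If $\EE t=\delta s$ with $s=\pm1$, its average is $\frac14(1+\delta'st')(1+\delta''st'')$.
\end{proof}

\subsection{Recursive Bisection Algorithm}

For $A\subset[n]$, call a pair $(a,b)$ \emph{crossing} if $a\in A$, $b\notin A$, and $\pi(a)>\pi(b)$.

\begin{lemma}\label{lem:bisect}
Let $\lambda=4\gamma^2n>0$. In time $O(n^2)$ we can find a set $A$ of size $\lfloor n/2\rfloor$ such that, for every $\pi$, the expected number of crossing pairs is at most $Cn^2\lambda^{-5/4}$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ exceeds a large constant. First consider Ranking By Wins on $m$ items with signal $\gamma/2$. By Hoeffding's inequality, two items whose ranks differ by $t$ are misordered with probability at most $e^{-\gamma^2t^2/m}$. Let $N_a$ be the number of items misordered relative to $a$. By Minkowski's inequality,
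\begin{equation}\label{eq:wins}
(\EE N_a^5)^{1/5}\le2\sum_{t\ge1}e^{-\gamma^2t^2/(5m)}\le C\sqrt m/\gamma .
\end{equation}

Split $T$ into two copies with signal $\gamma/2$. Put $k=\lfloor n/2\rfloor$ and $W=\lceil n\lambda^{-1/4}\rceil\le k$. In round one, rank all items by wins in the first copy, and let $M$ be the items in places $k-W+1,\dots,k+W$. In round two, reorder $M$ by wins within $M$ in the second copy. Let $A$ be the first $k$ items of the result.

Consider crossing pairs inside $M$. Each contains an item placed on the wrong side of the true median of $M$. If this item $a$ is the $t$-th from the median, then $N_a\ge t$ in round two. By \eqref{eq:wins} with $m=2W$, the expected number of these pairs is at most
\[
C\sum_{t\ge1}\min\Big\{\frac{\sqrt W}\gamma,\ \frac{W^{3/2}}{\gamma^3t^2}\Big\}\le\frac{CW}{\gamma^2}\le Cn^2\lambda^{-5/4}.
\]

Now let $(a,b)$ be crossing with $a\notin M$; the case $b\notin M$ is symmetric. Each of the $W$ items $c\in M\cap A$ was placed after $a$ in round one. It was also placed before $b$, in round one if $b\notin M$ and in round two otherwise. Since $\pi(b)<\pi(a)$, the item $c$ is misordered relative to $a$ or to $b$. Hence $N_a\ge W/2$ or $N_b\ge W/2$ in one of the rounds. By \eqref{eq:wins}, a given item has this property with probability at most $C(\sqrt n/(\gamma W))^5\le C\lambda^{-5/4}$. Each such item lies in at most $n$ pairs.
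\end{proof}

\begin{definition}[Recursive bisection]
Fix $\epsilon$ and a constant $B$, at least a large absolute constant $B_0$. Given a tournament on $m$ items with signal $\gamma_v$, put $\lambda_v=4\gamma_v^2m$.
\begin{enumerate}
\item If $\lambda_v\le B$, run the algorithm of Proposition~\ref{prop:leaf}.
\item Otherwise, split the tournament into copies with signals $\lambda_v^{-1/20}\gamma_v$ and $(1-\lambda_v^{-1/20})\gamma_v$. Apply Lemma~\ref{lem:bisect} to the first copy to get $A$. Recursively rank $A$ and its complement using the second copy, and concatenate the rankings.
\end{enumerate}
\end{definition}

Write $q(n,\gamma)=\gamma^2\sR(n,\gamma)/n$.

\begin{proposition}\label{prop:recursion}
Suppose $4\gamma^2n>B$. Recursive bisection runs in time $O_{B,\epsilon}(n^2)$. Its leaves have deterministic sizes $n_\ell$ and signals $\gamma_\ell$, with $B/4\le4\gamma_\ell^2n_\ell\le B$ and $(1-CB^{-1/20})\gamma\le\gamma_\ell\le\gamma$. Its output satisfies
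\begin{equation}\label{eq:recursion}
\frac{\gamma^2}n\,\EE\,d(\hat\pi,\pi)\le(1+\epsilon)(1+CB^{-1/20})\max_\ell q(n_\ell,\gamma_\ell)+CB^{-1/8}.
\end{equation}
\end{proposition}

\begin{proof}
Given $\pi$ and $A$, the second copy is still planted on $\pi$, so each recursive call receives a valid input. The parameter of a child lies in $[\lambda_v/4,2\lambda_v/3]$. Hence, over the internal nodes on any path from the root,
\[
\sum_v\lambda_v^{-1/20}\le CB^{-1/20},\qquad\sum_v\lambda_v^{-1/8}\le CB^{-1/8}.
\]
The first bound gives the claim on $\gamma_\ell$, and shows that every signal is at least $\gamma/2$.

Every misordered pair either lies in a leaf or is crossing at some node. The leaves give the first term of \eqref{eq:recursion}. At a node of size $m$, the first copy has parameter $\lambda_v^{9/10}$. So the expected number of crossing pairs there is at most $Cm^2\lambda_v^{-9/8}\le Cm\lambda_v^{-1/8}/\gamma^2$. Charging this equally to the $m$ items and summing along paths gives the second term. The work per level decreases geometrically, which gives the running time.
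\end{proof}

Since $q(n,\gamma)\le\gamma^2n$, taking $B=B_0$ shows that $q$ is bounded by an absolute constant. With Lemma~\ref{lem:super} and Fekete's lemma, it follows that $\kappa(\gamma)=\lim_nq(n,\gamma)<\infty$ for $\gamma>0$.

\subsection{Constant Signal}

Two things remain. We need an algorithm for $\gamma$ near $\frac12$, and we need to know that the small loss of signal in the recursion is harmless. Both rest on the following result.

\begin{theorem}[{\cite[Theorems 1 and 2]{BM}}]\label{thm:bm}
Fix $\gamma_0\in(0,\frac12)$ and $\beta>0$. Given $T\sim\sP_{n,\gamma_0}$, a polynomial-time algorithm outputs $\sigma$ such that $\|\sigma-\pi\|_\infty=O(\log n)$ except with probability $O(n^{-\beta})$. The exponent and the constants depend only on $\gamma_0$ and $\beta$.
\end{theorem}

We adapt the dynamic program of \cite{BM} from maximizing the likelihood to minimizing the posterior risk.

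\begin{proposition}\label{prop:dp}
Fix $\gamma_0\in(0,\frac14]$. For all large $n$ and all $\gamma\in[\gamma_0,\frac12]$, a polynomial-time algorithm has risk at most $(1+n^{-4})\sR(n,\gamma)$. Its output satisfies $\|\hat\pi-\pi\|_\infty=O(\log n)$ except with probability $n^{-6}$. The exponent and the constants depend only on $\gamma_0$.
\end{proposition}

\begin{proof}
Put $p=\frac12-\gamma$. We first find $\sigma$ and an integer $b=O(\log n)$ with $\PP[\|\sigma-\pi\|_\infty>b]\le pn^{-6}$. If $p\ge n^{-10}$, lower the signal to $\gamma_0$ by Lemma~\ref{lem:split} and use Theorem~\ref{thm:bm} with $\beta=17$. If $p<n^{-10}$, use Ranking By Wins and $b=2$. This fails only if at least two edges disagree with $\pi$, which has probability at most $n^4p^2\le pn^{-6}$.

Let $\mathcal B=\{\tau:\|\tau-\sigma\|_\infty\le b\}$. We output a minimizer $\hat\pi$ of the posterior expectation of $d(\hat\pi,\pi)\mathbf1\{\pi\in\mathcal B\}$. Its risk is at most $\sR(n,\gamma)+\binom n2pn^{-6}$, and $\sR(n,\gamma)\ge\sR(2,\gamma)=p$. This proves the risk bound.

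To compute $\hat\pi$, note that $\tau\in\mathcal B$ exactly when, for each $k$, its first $k$ items include $\{i:\sigma(i)\le k-b\}$ and are included in $\{i:\sigma(i)\le k+b\}$. There are at most $4^b$ such sets for each $k$. So $\mathcal B$ is the set of paths through a layered graph of polynomial size, and the likelihood is a product along the path. Dynamic programming then gives the posterior probability of $\{\pi\in\mathcal B,\ \pi(i)<\pi(j)\}$ for all $i,j$.

If $\sigma(j)-\sigma(i)>2b$, then every $\tau\in\mathcal B$ puts $i$ before $j$. So does the minimizer, since otherwise swapping $i$ and $j$ would bring it strictly closer to every $\tau\in\mathcal B$. Hence $\|\hat\pi-\sigma\|_\infty\le2b$, and $\hat\pi$ is a shortest path in the analogous graph of width $2b$. Finally, $\|\hat\pi-\pi\|_\infty\le3b$ whenever $\pi\in\mathcal B$.
\end{proof}

\begin{lemma}\label{lem:continuous}
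The function $\kappa$ is continuous on $(0,\frac12]$.
\end{lemma}

\begin{proof}
Fix $\gamma_0\in(0,\frac14]$ and let $\gamma\ge\gamma_0$. Constants in this proof depend only on $\gamma_0$. Let $\mathsf A$ be the estimator of Proposition~\ref{prop:dp}, and put $r(x)=\max_{m\le x}\sR(m,\gamma)/m$. We show that
\begin{equation}\label{eq:halving}
\sR(n,\gamma)\le n\,r(0.6n)+O(n^{0.95}).
\end{equation}
This gives $r(n)\le r(0.6n)+O(n^{-0.05})$, and hence $r(\infty)\le r(n)+O(n^{-0.05})$ uniformly in $\gamma$. Each $r(n)$ is continuous in $\gamma$, because $\sR(m,\gamma)$ is a minimum of finitely many polynomials. So $\kappa(\gamma)=\gamma^2r(\infty)$ is continuous.

To prove \eqref{eq:halving}, we bisect by setting aside a few items, so that no signal is lost. Call $\lceil n^{0.9}\rceil$ fixed items \emph{pivots}, and proceed as follows.
\begin{enumerate}
\item Rank the pivots with $\mathsf A$, and let $M$ be the $\lceil\log^2n\rceil$ pivots in the middle.
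\item Put each other item $v$ in $V_1$ if $\sum_{u\in M}T_{v,u}>0$, and in $V_2$ otherwise.
\item Rank $V_1$ and $V_2$ separately with $\mathsf A$, and concatenate to get $\tau$.
\item Put the pivots in the places given by $\mathsf A(T)$, and fill the other places in the order $\tau$.
\end{enumerate}
Let $J$ be the smallest interval containing $\pi(M)$. Except with probability $O(n^{-3})$, all of the following hold.
\begin{itemize}
\item Every call to $\mathsf A$ displaces each item by $O(\log n)$.
\item We have $J\subset[0.45n,0.55n]$ and $|J|\le n^{0.2}$. This is because the ranks of the pivots form a uniformly random set, with gaps at most $n^{0.1}\log^2n$.
\item Every non-pivot with rank below $J$ is in $V_1$, and every non-pivot with rank above $J$ is in $V_2$, by Hoeffding's inequality. In particular $0.4n\le|V_1|,|V_2|\le0.6n$.
\end{itemize}
The exceptional event contributes $o(1)$ to the risk. Steps 1 and 2 read no edge inside $V_1\cup V_2$, so the expected number of errors within $V_1$ and $V_2$ is at most $n\,r(0.6n)+O(1)$. At most $|J|^2\le n^{0.4}$ errors lie between $V_1$ and $V_2$.

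It remains to count errors involving a pivot $u$. There are $O(\log n)$ with other pivots. Let $k$ be the true number of non-pivots before $u$. Step 4 inserts $u$ within $O(\log n)$ of the $k$-th gap of $\tau$. Let $e(k)$ be the size of the symmetric difference between the first $k$ items of $\tau$ and the true first $k$ non-pivots. Then $u$ has at most $e(k)+O(\log n)$ errors with non-pivots. If $\pi(u)\notin J$, the non-pivots on one side of $u$ form a true initial segment of $V_1$ or a true final segment of $V_2$, so $e(k)=O(\log n)$. Since $|e(k+1)-e(k)|\le2$, the at most $n^{0.2}$ pivots with $\pi(u)\in J$ have $e(k)=O(n^{0.2})$. The pivots thus contribute $O(n^{0.9}\log n)$ errors, which proves \eqref{eq:halving}.
\end{proof}

\subsection{Optimality of the Algorithm and the Leading Constant}

\begin{proof}[Proof of Part 2 of Theorem~\ref{thm:value}]
Define $\kappa(0)=\sup_\lambda\lambda\rho(\lambda)/8$. By Part 1, $q(m,\gamma)\to\lambda\rho(\lambda)/8$ when $m\to\infty$ and $4\gamma^2m\to\lambda$. So $\kappa(0)$ is positive and finite. For $0<\gamma<\frac12$ we have $\kappa(\gamma)\ge q(2,\gamma)>0$.

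Suppose $\gamma^2n\to\infty$ and $\gamma\to\gamma_*$. By Lemma~\ref{lem:super}, $q(n,\gamma)\ge(1-m/n)\,q(m,\gamma)$ for every $m$. Take $m$ fixed if $\gamma_*>0$, and take $m=\lfloor\lambda/(4\gamma^2)\rfloor$ with $\lambda$ fixed if $\gamma_*=0$. Optimizing over $m$ or $\lambda$ gives $\liminf q(n,\gamma)\ge\kappa(\gamma_*)$.

If $\gamma_*>0$, the matching upper bound follows from $q(n,\gamma)\le\kappa(\gamma)$ and Lemma~\ref{lem:continuous}. If $\gamma_*=0$, use \eqref{eq:recursion} with $B$ fixed. The leaf sizes tend to infinity and their parameters stay in $[B/4,B]$. By Part 1, applied along subsequences, $\limsup\max_\ell q(n_\ell,\gamma_\ell)\le\kappa(0)$. Letting $B\to\infty$ and $\epsilon\to0$ gives $\limsup q(n,\gamma)\le\kappa(0)$.

Thus $q(n,\gamma)\to\kappa(\gamma_*)$. Taking $n$ very large in terms of $\gamma$ shows that $\kappa$ is continuous at $0$. By compactness, $q(n,\gamma)-\kappa(\gamma)\to0$ uniformly as $\gamma^2n\to\infty$. Fixing a large value of $4\gamma^2n$ and letting $n\to\infty$ then gives $\lambda\rho(\lambda)/8\to\kappa(0)$.
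\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\epsilon$ is small. For $\gamma>\frac14$, use Proposition~\ref{prop:dp} with $\gamma_0=\frac14$, or exhaustive search if $n$ is bounded in terms of $\epsilon$. For $\gamma\le\frac14$, use recursive bisection. If $4\gamma^2n\le B$, Proposition~\ref{prop:leaf} applies directly.

Otherwise, bound $q(n_\ell,\gamma_\ell)\le\kappa(\gamma_\ell)$ in \eqref{eq:recursion}. On $[0,\frac14]$, the function $\kappa$ is uniformly continuous and bounded away from zero. So for $B$ large in terms of $\epsilon$ alone, the right side of \eqref{eq:recursion} is at most $(1+2\epsilon)\kappa(\gamma)$. For such $B$ we also have $q(n,\gamma)\ge(1-\epsilon)\kappa(\gamma)$, by Part 2 of Theorem~\ref{thm:value}. Rescaling $\epsilon$ completes the proof.
\end{proof}

\begin{proof}[Proof of Part 3 of Theorem~\ref{thm:value}]
Let $\iota(\lambda)$ be the limit of $\frac1nI(\pi;T)$ from Theorem~\ref{thm:posterior}. We estimate it in two ways as $\lambda\to\infty$.

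First, $\iota(\lambda)=\log\lambda+O(1)$. For the upper bound, divide $[0,1]$ into $k=\lceil\lambda\rceil$ equal intervals, and reveal which one contains each $X_i$. This has entropy $n\log k$. After that, only the pairs in a common interval are informative, and they carry at most $\binom n2D_\gamma/k=O(n)$ information in total. For the lower bound, the optimal estimator satisfies $\EE\sum_i|\hat\pi(i)-\pi(i)|\le2\sR(n,\gamma)\le Cn^2/\lambda$, by the Diaconis-Graham inequality \cite{DG}. An integer variable with mean absolute value $a$ has entropy at most $\log(1+a)+C$. So the conditional entropy of $\pi$ given $T$ is at most $n\log(n/\lambda)+O(n)$, while its entropy is $n\log n-O(n)$.

Second, we use an analogue of the I-MMSE formula \cite{GSV}. Put $\delta=2\gamma$. For an edge $e$, let $m_e$ be the conditional mean of $\pi(e)$ given all other edges. Differentiating in the bias of one edge at a time gives
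\[
\frac{d}{d\delta}I(\pi;T)=\sum_e\EE\big[\artanh\delta-m_e\artanh(\delta m_e)\big].
\]
Let $\pi'$ be a posterior sample. Since $m_e=\EE[\pi(e)\mid T]+O(\delta)$, the right side is $2\delta\,\EE\,d(\pi,\pi')+O(\delta^2n^2)$. Also $\sR(n,\gamma)\le\EE\,d(\pi,\pi')\le2\sR(n,\gamma)$, by optimality and the triangle inequality. Integrating in $u=\delta^2n$ and using Part 1 gives
\[
\frac12\int_0^\lambda\rho(u)\,du\le\iota(\lambda)\le\int_0^\lambda\rho(u)\,du .
\]
By Part 2, $\rho(u)\sim8\kappa(0)/u$. Dividing by $\log\lambda$ yields $4\kappa(0)\le1\le8\kappa(0)$.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{KSWY24}

\bibitem[ASS03]{ASS} M.~Aizenman, R.~Sims, and S.~L. Starr. Extended variational principle for the Sherrington-Kirkpatrick spin-glass model. \emph{Physical Review B}, 68, 2003.

\bibitem[BBH19]{BBH} M.~Brennan, G.~Bresler, and W.~Huleihel. Universality of computational lower bounds for submatrix detection. In \emph{COLT}, 2019.

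\bibitem[BM08]{BM} M.~Braverman and E.~Mossel. Noisy sorting without resampling. In \emph{SODA}, 2008. arXiv:0707.1051.

\bibitem[BM11]{BaM} M.~Bayati and A.~Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Transactions on Information Theory}, 57, 2011.

\bibitem[CM21]{CM} G.~T. Cantwell and C.~Moore. Belief propagation for permutations, rankings, and partial orders. arXiv:2110.00513, 2021.

\bibitem[DAM17]{DAM} Y.~Deshpande, E.~Abbe, and A.~Montanari. Asymptotic mutual information for the balanced binary stochastic block model. \emph{Information and Inference}, 6, 2017.

\bibitem[DG77]{DG} P.~Diaconis and R.~L. Graham. Spearman's footrule as a measure of disarray. \emph{Journal of the Royal Statistical Society, Series B}, 39, 1977.

\bibitem[dJ87]{deJong} P.~de~Jong. A central limit theorem for generalized quadratic forms. \emph{Probability Theory and Related Fields}, 75, 1987.

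\bibitem[GCV24]{GCV} M.~Graf, A.~Carpentier, and N.~Verzelen. Optimal level set estimation for non-parametric tournament and crowdsourcing problems. arXiv:2408.15356, 2024.

\bibitem[GLLP25]{GLLP} B.~Geissmann, S.~Leucci, C.-H. Liu, and P.~Penna. An optimal sorting algorithm for persistent random comparison faults. arXiv:2508.19785, 2025.

\bibitem[GSV05]{GSV} D.~Guo, S.~Shamai, and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Transactions on Information Theory}, 51, 2005.

\bibitem[Jan95]{Janson} S.~Janson. Random regular graphs: asymptotic distributions and contiguity. \emph{Combinatorics, Probability and Computing}, 4, 1995.

\bibitem[KSWY24]{KSWY} D.~Kunisky, D.~A. Spielman, A.~S. Wein, and X.~Yu. Statistical inference of a ranked community in a directed graph. arXiv:2411.19885, 2024.

\bibitem[KSY24]{KSY} D.~Kunisky, D.~A. Spielman, and X.~Yu. Inference of rankings planted in random tournaments. arXiv:2407.16597, 2024.

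\bibitem[LM19]{LM} M.~Lelarge and L.~Miolane. Fundamental limits of symmetric low-rank matrix estimation. \emph{Probability Theory and Related Fields}, 173, 2019.

\bibitem[MWR18]{MWR} C.~Mao, J.~Weed, and P.~Rigollet. Minimax rates and efficient algorithms for noisy sorting. In \emph{ALT}, 2018. arXiv:1710.10388.

\bibitem[YP24]{YP} Q.~Yu and Y.~Polyanskiy. Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations. \emph{IEEE Transactions on Information Theory}, 70, 2024.

\end{thebibliography}

\end{document}
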